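\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\CC}{\mathsf{C}}
\newcommand{\CCb}{\overline{\mathsf{C}}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\sVec}{\mathsf{sVec}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\f}{\mathrm{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\zz}{\mathfrak{z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bell}{Bell}
\DeclareMathOperator{\tr}{tr}

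\title[A classification theorem for circuit algebras]{Brauer diagrams, Bell numbers, and a classification theorem for circuit algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Circuit algebras are linked to the classical groups through Brauer diagrams. This paper shows that, for semisimple circuit algebras in characteristic zero, the link is detected by size alone. Either such an algebra grows at least as fast as the Bell numbers, up to a subexponential factor, or it consists of the invariants of a supergroup acting on coloured Brauer diagrams. For semisimple symmetric tensor categories, this extends Deligne's theorem from exponential growth up to the growth of $\Rep(S_t)$, where it stops being true. The proof rests on a freeness theorem: in every such category, the Schur-finite part of a symmetric algebra is again a symmetric algebra.
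\end{abstract}

\maketitle

\section{Introduction}

Circuit algebras were introduced in the study of finite-type invariants \cite{BND17}, and in their oriented form they are wheeled props \cite{DHR21}. Raynor \cite{Ray21} identified them with symmetric lax monoidal functors on categories of Brauer diagrams, and so connected them with the representation theory of the classical groups. This raises a converse question. \emph{Which circuit algebras come from classical groups?}

For groups of finite rank there are good answers. Schrijver \cite{Sch08}, Derksen and Makam \cite{DM23} and Raynor \cite{Ray24} characterise circuit algebras of invariant tensors, the last two by explicit relations. Deligne's theorem \cite{Del02} needs no relations at all: a symmetric tensor category in characteristic zero comes from a supergroup as soon as its tensor powers grow at most exponentially.

The algebras of Brauer diagrams themselves grow factorially, so they lie outside these results. They share the superexponential range with Deligne's category $\Rep(S_t)$ \cite{Del07}, with Knop's categories \cite{Kno07}, and with the categories that Harman and Snowden attach to oligomorphic groups \cite{HS22}. The general fact known about growth in this range is Deligne's lower bound $n!$ for the dimension of $\End(X^{\otimes n})$. To my knowledge, no classification by growth has been obtained beyond the exponential case.

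This paper gives such a classification for semisimple circuit algebras. These are the algebras of invariant tensors of an object $X$ in a semisimple symmetric tensor category, over an algebraically closed field $\Bbbk$ of characteristic zero. Put
\[ d_n=\dim\End(X^{\otimes n}), \]
and let $\Bell(n)$ be the number of partitions of a set with $n$ elements.

\begin{thm}\label{thm growth}
For every object $X$ of a semisimple symmetric tensor category, exactly one of the following holds:
\begin{enumerate}[(1)]
\item $d_n\le C^n$ for some constant $C$;
\item $\lim_n (d_n/n!)^{1/n}$ exists and is a positive integer;
\item $\liminf_n (d_n/\Bell(2n))^{1/n}\ge 1$.
\end{enumerate}
\end{thm}

Since $\Bell(2n)=(n!)^{2-o(1)}$, the gap between (2) and (3) is wide. The bound in (3) is optimal, because the permutation object of $\Rep(S_t)$ has $d_n=\Bell(2n)$. Everything below that bound is classical:

\begin{thm}\label{thm classification}
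Suppose that $\liminf_n (d_n/\Bell(2n))^{1/n}<1$. Then there is a tensor functor
\[ \langle X\rangle\longrightarrow \sVec\boxtimes\Rep(G_1)\boxtimes\dots\boxtimes\Rep(G_r),\qquad G_i\in\{GL_{t_i},O_{t_i}\},\quad t_i\in\Bbbk\setminus\mathbb Z, \]
on the category generated by $X$. It takes $X$ to a direct sum of copies of the unit, the standard objects, their duals, and parity shifts of these. The circuit algebra of $X$ is the algebra of invariants of an affine supergroup acting on the corresponding algebra of coloured Brauer diagrams.

Conversely, if such a functor exists, then $d_n\le C^n n!$ for some $C$.
\end{thm}

The case $r=0$ is the semisimple case of Deligne's theorem, which is used in the proof.

The main technical result has no growth hypothesis. Call an object \emph{finite} if it is killed by a Schur functor, and write $Y_\f$ for the largest subobject of $Y$ that is a sum of finite objects.

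\begin{thm}[Theorem \ref{thm free}]\label{thm free intro}
For every object $X$ of a semisimple symmetric tensor category, the algebra $(\Sym X)_\f$ is the symmetric algebra on a graded subobject. In particular, if every finite object is a multiple of $\one$, then the ring of invariants $\Hom(\one,\Sym X)$ is a polynomial ring.
\end{thm}

For a reductive group, polynomial rings of invariants are exceptional. Theorem \ref{thm free intro} says that finite objects are the only obstruction. It explains at once why symmetric functions, quasisymmetric functions and stable trace invariants of matrices form polynomial rings: they are the invariants in $\Rep(S_t)$, in the Delannoy category \cite{HSS24} and in $\Rep(GL_t)$. In the language of \cite{Ray21}, a semisimple circuit algebra with no nontrivial finite objects is a \emph{free} algebra for the graded monoid monad $\mathbb L$.

Two combinatorial results are close in spirit, though neither is used. Cameron \cite{Cam97} proved that many orbit algebras of oligomorphic groups are polynomial. Balogh, Bollob\'as and Weinreich \cite{BBW05} found a jump to the Bell numbers in the growth of hereditary graph properties.

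\subsection{Details and overview}

Section \ref{sec CA} fixes the dictionary between circuit algebras and tensor categories. Section \ref{sec reduce} uses Deligne's theorem to remove the finite objects. Section \ref{sec background} contains two lemmas of commutative algebra. The first is the polynomiality criterion of Erman, Sam and Snowden \cite{ESS19}, in a super version.

Theorem \ref{thm free intro} is proved in Section \ref{sec free}. After base change to a large algebra, built by a method from \cite{Del02}, the invariants become a polynomial ring. This step resembles the shift theorem of \cite{BDES23}. The new step is the return to the original category. If an invariant becomes a sum of products after base change, then its partial derivatives generate an ideal with finitely many generators. This ideal descends, and its generators must then be finite objects. The use of partial derivatives to study such decompositions goes back to Ananyan and Hochster \cite{AH20}.

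Section \ref{sec graft} shows that a single free generator with three or more legs forces generators with arbitrarily many legs. Theorems \ref{thm growth} and \ref{thm classification} are deduced in Section \ref{sec growth}.

\section{Circuit algebras and tensor categories}\label{sec CA}

This section sets out the terminology and the known results that are needed later.

\subsection{Semisimple circuit algebras}

In this paper, a \emph{tensor category} is an essentially small, semisimple, rigid symmetric $\Bbbk$-linear category with finite dimensional morphism spaces and $\End(\one)=\Bbbk$. In such a category, simple objects have nonzero dimension and nilpotent endomorphisms have trace zero. \emph{Tensor functors} are linear and symmetric strong monoidal. They are automatically exact and faithful. Ind-objects are direct sums of simple objects, so $\otimes$ and $\Hom(\one,-)$ are exact on ind-objects. The tensor subcategory generated by $X$ is denoted by $\langle X\rangle$.

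An oriented circuit algebra $\cA$ in vector spaces is a symmetric lax monoidal functor on the category of oriented Brauer diagrams \cite{Ray21}. It determines a rigid symmetric category whose objects are words in $\{+,-\}$, with $\Hom(\mathbf c,\mathbf d)=\cA(\mathbf c^*\mathbf d)$.

\begin{defn}
The circuit algebra $\cA$ is \emph{semisimple} if this category becomes a tensor category when direct sums and summands are adjoined.
\end{defn}

Equivalently, there is an object $X$ of a tensor category such that
\[ \cA(c_1,\dots,c_n)=\Hom(\one,X^{c_1}\otimes\dots\otimes X^{c_n}),\qquad X^+=X,\quad X^-=X^*. \]
Then $d_n$ is the dimension of the component of $\cA$ with $n$ inputs and $n$ outputs. Nonoriented and finitely coloured circuit algebras are treated in the same way, with $X$ the direct sum of the colours.

\subsection{Brauer circuit algebras}\label{ssec Brauer}

Let $\sVec$ be the category of finite dimensional super vector spaces, with odd line $\Pi\one$. If a tensor category contains $\sVec$, write $\Pi Y=\Pi\one\otimes Y$ and
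\[ \Gamma(Y)=\Hom(\one,Y)\oplus\Hom(\Pi\one,Y). \]
So $\Gamma$ is an exact symmetric lax monoidal functor to super vector spaces.

The categories $\Rep(GL_t)$ and $\Rep(O_t)$ are obtained from linear combinations of oriented and nonoriented Brauer diagrams, by giving each closed component the value $t$ and adjoining sums and summands. The first is freely generated by a dualisable object of dimension $t$. The second is freely generated by an object of dimension $t$ with a nondegenerate symmetric form. Each is semisimple precisely when $t\notin\mathbb Z$ \cite[Sections 9 and 10]{Del07}.

Let $\DD=\sVec\boxtimes\Rep(G_1)\boxtimes\dots\boxtimes\Rep(G_r)$, where each $G_i$ is $GL_{t_i}$ or $O_{t_i}$, and let $V_i$ be the standard object of the $i$th factor.

\begin{defn}
An object $X$ of $\DD$ is \emph{linear} if it is a direct sum of copies of the objects $\one$, $V_i$, $V_i^*$ and their parity shifts. The \emph{Brauer circuit algebra} of a linear object $X$ has the components $\Gamma(X^{c_1}\otimes\dots\otimes X^{c_n})$.
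\end{defn}

A basis element of such a component is given by a choice of summand for each leg, together with a coloured Brauer diagram on the legs that are not labelled by $\one$ or $\Pi\one$. Hence, if $X$ has $\ell$ summands, then
\begin{equation}\label{eq Brauer bound}
\dim\End(X^{\otimes n})\le \ell^{2n}(2n-1)!!\le(2\ell^2)^n\,n!.
\end{equation}

\subsection{Finite objects}

The finite objects of a tensor category $\CC$ form a tensor subcategory $\CC_\f$. By Deligne's theorem \cite[Th\'eor\`eme 0.6]{Del02}, there is a tensor functor $\omega\colon\CC_\f\to\sVec$ that identifies $\CC_\f$ with the category $\Rep(H,\varepsilon)$. Here $H$ is an affine supergroup, $\varepsilon\in H(\Bbbk)$ has square $1$, and $\Rep(H,\varepsilon)$ consists of the representations on which $\varepsilon$ acts as the parity automorphism. In particular, $\omega(Y_\f)^H=\Hom(\one,Y)$.

For all $Y$ and $Z$, we have $(Y^*)_\f=(Y_\f)^*$ and $Y_\f\otimes Z_\f\subset(Y\otimes Z)_\f$. So $Y\mapsto Y_\f$ is lax monoidal.

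\section{Removing the finite objects}\label{sec reduce}

The purpose of this section is to reduce to categories that have as few finite objects as possible. The construction is a de-equivariantisation. Some care is needed because $H$ may have odd directions.

\begin{defn}
A tensor category containing $\sVec$ is \emph{purely infinite} if all of its finite objects lie in $\sVec$.
\end{defn}

\begin{prop}\label{prop reduce}
For every tensor category $\CC$, there is a purely infinite tensor category $\CCb$ and a tensor functor $Y\mapsto\overline Y$ from $\CC$ to $\CCb$, with a natural monoidal isomorphism $\Gamma(\overline Y)\cong\omega(Y_\f)$. Every object of $\CCb$ is a summand of an object $\overline Y\oplus\Pi\overline Y$.
\end{prop}

\begin{proof}
Apply the lax monoidal functor $Y\mapsto\omega(Y_\f)$ to the internal morphism objects of $\CC$. This gives a rigid symmetric category enriched in $\sVec$, with the same objects as $\CC$ and with morphism spaces $E(Y,Z)=\omega((Y^*\otimes Z)_\f)$. The supergroup $H$ acts on these spaces, compatibly with composition and tensor product, and $E(Y,Z)^H=\Hom(Y,Z)$. To obtain $\CCb$, adjoin parity shifts, direct sums and images of even idempotents, and keep the even morphisms. It remains to show that $\CCb$ is semisimple and purely infinite.

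Fix $Y$ and put $E=E(Y,Y)$. The endomorphism algebra of $\overline Y\oplus\Pi\overline Y$ is the crossed product of $E$ by its parity automorphism. So semisimplicity follows if the Jacobson radical $J$ of $E$ is zero.

Suppose that $J\ne0$. The trace pairing on $Y^*\otimes Y$ is nondegenerate, so the same is true on its finite part. Since $J$ is an ideal, it follows that $\tr(J)\neq0$. Now $H$ acts on $E$ through an algebraic quotient, whose Lie superalgebra has some finite odd dimension $e$. The even subgroup of this quotient preserves $J$. Take $n>e$, and let $N\subset E^{\otimes n}$ be the subrepresentation generated by $J^{\otimes n}$. By the Poincar\'e--Birkhoff--Witt theorem, $N$ is spanned by the results of applying at most $e$ odd Lie algebra elements to $J^{\otimes n}$. In every resulting term, at least one tensor factor still lies in $J$. Hence $N$ is contained in a nilpotent ideal of $E^{\otimes n}$.

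The invariant functional $\tr^{\otimes n}$ is nonzero on $N$. Since $\CC_\f$ is semisimple, it is nonzero on $N^H$. The image of $N^H$ in $E(Y^{\otimes n},Y^{\otimes n})$ therefore contains a nilpotent endomorphism of $Y^{\otimes n}$ in $\CC$ with nonzero trace. This is impossible, so $J=0$.

Now let $Y$ be simple, and let $z\in E$ be the projection onto the finite part of $\overline Y$. This is a central idempotent, so every derivation of $E$ kills it. Moreover, $z$ is the largest even idempotent whose image is killed by a Schur functor, and that condition is preserved by the even subgroup of $H$. Therefore $z$ lies in $E^H=\Bbbk$. If $z=0$, then $\overline Y$ has no finite summand. If $z=1$, then $Y$ is finite, since $\CC\to\CCb$ is faithful, and $\overline Y\cong\omega(Y)$ by construction. Hence $\CCb$ is purely infinite.
\end{proof}

\section{Background on polynomial superalgebras}\label{sec background}

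Let $K$ be a field of characteristic zero. A \emph{polynomial superalgebra} is a free supercommutative $K$-algebra on a possibly infinite set of even and odd generators. If $\cR$ is a graded algebra, then $\cR_+$ denotes its ideal of positive degree. The word \emph{homogeneous} refers to both degree and parity.

The first lemma is due to Erman, Sam and Snowden \cite{ESS19} in the even case. Their argument is included to show that it allows odd generators.

\begin{lem}\label{lem ESS}
Let $\cR$ be an $\mathbb N$-graded supercommutative algebra with $\cR_0=K$. Assume that, for each nonzero homogeneous $f\in\cR_+$, there is a homogeneous $K$-linear derivation $\partial$ of negative degree with $\partial f\ne0$. Then any homogeneous lift $\mathcal E$ of a basis of $\cR_+/\cR_+^2$ freely generates $\cR$.
\end{lem}

\begin{proof}
The set $\mathcal E$ generates $\cR$. Assume inductively that its elements of degree less than $d$ freely generate a subalgebra $B$, and let $\mathcal E_d$ be the set of its elements of degree $d$. Each derivation $\partial$ of negative degree preserves $B$ and maps $\mathcal E_d$ into $B$. So it acts on the free algebra $B[\mathcal E_d]$. There it preserves the ideal of relations and supercommutes with the partial derivatives in the variables $\mathcal E_d$.

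Suppose that $P$ is a nonzero homogeneous relation of least degree. Then $\partial P=0$ for every $\partial$. Let $r\ge1$ be the order of $P$ in the variables $\mathcal E_d$. The coefficients of the terms of order $r$ are killed by every $\partial$, so they are scalars. Applying $r-1$ suitable partial derivatives to $P$ gives an element $\sum_{f\in\mathcal E_d}c_ff+b$ that is killed by every $\partial$. Here the $c_f\in K$ are not all zero, and $b\in B$ has degree $d$. By hypothesis this element vanishes in $\cR$. Since $b\in\cR_+^2$, this contradicts the choice of $\mathcal E$.
\end{proof}

\begin{lem}\label{lem depth}
Let $B$ be a polynomial superalgebra on $s$ generators of positive degree, and let $\cM$ be a flat supercommutative $B$-algebra. Let $D_0,\dots,D_s$ be a regular sequence of even elements of $\cM$. If $N$ is a finitely generated graded $B$-module, then no nonzero element of $\cM\otimes_BN$ is killed by all of $D_0,\dots,D_s$.
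\end{lem}

\begin{proof}
Let $\delta(N)$ be the least degree in which the Koszul cohomology of $D_0,\dots,D_s$ on $\cM\otimes_BN$ is nonzero. We must show that $\delta(N)\ge1$, and we know that $\delta(B)\ge s+1$. By flatness, short exact sequences of $B$-modules give long exact sequences in Koszul cohomology.

Let $B'$ be the quotient of $B$ by its odd generators. Then $B$ has a finite filtration whose subquotients are copies of $B'$, up to shifts. If $F\subset B$ is the smallest step, then $\delta(B/F)\ge\delta(B')$. So the cohomology of $F$ in degree $\delta(B')$ injects into that of $B$, and $\delta(B')\ge s+1$.

By Hilbert's syzygy theorem, a finitely generated graded $B'$-module has a free resolution of length at most $s$. Hence it has $\delta\ge1$. Finally, $N$ has a finite filtration whose subquotients are such modules.
\end{proof}

\section{A freeness theorem}\label{sec free}

This section proves Theorem \ref{thm free intro}. In Sections \ref{ssec sections} and \ref{ssec descent}, the category $\CC$ is purely infinite, and an \emph{algebra} is a commutative algebra in the category of its ind-objects.

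\subsection{An algebra with enough sections}\label{ssec sections}

The following lemma adapts Deligne's method for splitting objects after base change \cite[Section 2]{Del02}.

\begin{lem}\label{lem sections}
There is an algebra $R$ such that $K=\Gamma(R)$ is a purely even field and the following holds. For all objects $Y,Z$ and every nonzero homogeneous $f\in\Gamma(Y\otimes Z\otimes R)$, there is a homogeneous $\xi\in\Gamma(Y^*\otimes R)$ whose contraction with $f$ is nonzero in $\Gamma(Z\otimes R)$.
\end{lem}

\begin{proof}
Call a nonzero algebra \emph{simple} if it has no proper nonzero ideal. Every nonzero algebra has a simple quotient, morphisms between simple algebras are injective, and the union of a chain of simple algebras is simple. If $R$ is simple, then multiplication by a nonzero homogeneous element of $\Gamma(R)$ is bijective. Odd elements have square zero, so $\Gamma(R)$ is a purely even field.

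By transfinite induction, starting from $\one$, it suffices to treat a single $f$ over a simple algebra $R$, and to find $\xi$ over a simple extension of $R$. Replacing $Z$ by $\Pi Z$ if necessary, assume that $f$ is even.

The $R$-linear map $(Y\otimes Z)^*\otimes R\to R$ defined by $f$ is surjective, because $R$ is simple. Its tensor powers over $R$ are also surjective, so
\[ f^{\otimes n}\in\Gamma(Y^{\otimes n}\otimes Z^{\otimes n}\otimes R) \]
is nonzero for every $n$. This element is invariant under the diagonal action of the symmetric group $\Sigma_n$. So, for the action on $Y^{\otimes n}$ alone, its annihilator is a proper two-sided ideal of $\Bbbk\Sigma_n$.

Suppose that the symmetriser of $\Sigma_a$ kills $f^{\otimes a}$ and that the antisymmetriser of $\Sigma_b$ kills $f^{\otimes b}$. For $n\ge ab$, every Young diagram of size $n$ has a row of length at least $a$ or a column of length at least $b$. So these two elements generate the unit ideal of $\Bbbk\Sigma_n$, which is a contradiction. It follows that $f$ is not nilpotent in at least one of the graded algebras
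\[ \Sym(Y\oplus Z)\otimes R,\qquad \Sym(\Pi Y\oplus\Pi Z)\otimes R. \]
In that algebra $f$ has positive degree, so $f-1$ generates a proper ideal. Let $R'$ be a simple quotient in which $f=1$. The tautological elements $\xi\in\Gamma(Y^*\otimes R')$ and $\eta\in\Gamma(Z^*\otimes R')$ are homogeneous, and the contraction of $\xi\otimes\eta$ with $f$ is $\pm1$.
\end{proof}

Fix such an algebra $R$. For each object $Y$, define the graded $K$-algebra
\[ \cR(Y)=\Gamma(\Sym Y\otimes R). \]
Let $d\colon\Sym Y\to\Sym Y\otimes Y$ be the universal derivation. By Euler's formula, $d$ followed by multiplication acts as the scalar $n$ in degree $n$.

\begin{cor}\label{cor big}
The algebra $\cR(Y)$ is freely generated by any homogeneous lift of a basis of $\cR(Y)_+/\cR(Y)_+^2$. For every ind-object $Z$, the $\cR(Y)$-module $\Gamma(\Sym Y\otimes Z\otimes R)$ is free.
\end{cor}

\begin{proof}
If $f\in\cR(Y)$ is nonzero and homogeneous of positive degree, then $df\ne0$ by Euler's formula. By Lemma \ref{lem sections}, the contraction of $df$ with some $\xi\in\Gamma(Y^*\otimes R)$ is nonzero. Contraction of $d$ with $\xi$ is a derivation of degree $-1$, so Lemma \ref{lem ESS} applies.

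For the second statement, we may assume that $Z$ is an object. Choose free generators of $\cR(Y\oplus Z)$ that are homogeneous in $Y$ and in $Z$. The module in question is the part of degree one in $Z$. It is free over $\cR(Y)$ on the generators of degree one in $Z$.
\end{proof}

\subsection{Descent}\label{ssec descent}

Now extend the scalars of $\CC$ from $\Bbbk$ to $K$. This changes neither the simple objects nor their finiteness, and $R$ becomes an algebra in the extended category. \emph{In this subsection, all tensor products are taken over $K$.}

Fix an object $X$, and put
\[ S=\Sym X,\qquad A=\Gamma(S),\qquad \cR=\cR(X)=\Gamma(S\otimes R). \]
Since $\one\to R$ is injective, $A$ is a subalgebra of $\cR$.

\begin{prop}\label{prop descent}
We have $A\cap\cR_+^2=A_+^2$.
\end{prop}

\begin{proof}
Let $T\in A\cap\cR_+^2$ be nonzero and homogeneous of degree $n$. By Corollary \ref{cor big}, $T$ is a polynomial in finitely many free generators $b_1,\dots,b_s$ of $\cR$, each of degree less than $n$. Let $T_i\in\cR_+$ be the partial derivative of this polynomial with respect to $b_i$. With suitable sign conventions for these derivatives,
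\begin{equation}\label{eq chain}
dT=\sum_i db_i\cdot T_i,\qquad nT=\sum_i\deg(b_i)\,b_iT_i.
\end{equation}
Let $I\subset S\otimes R$ be the ideal generated by $T_1,\dots,T_s$. We will show that $I$ is extended from an ideal of $S$.

\medskip
\emph{Step 1: a regular sequence.}
The elements $db_i$ of $\Omega=\Gamma(S\otimes X\otimes R)$ are linearly independent modulo $\cR_+\Omega$. Indeed, multiplication $\Omega\to\cR_+$ sends $db_i$ to $\deg(b_i)b_i$, and sends $\cR_+\Omega$ into $\cR_+^2$.

For $0\le\nu\le s$ and $1\le j\le s$, let $X_{\nu j}$ be a copy of $X$ if $b_j$ is even, and a copy of $\Pi X$ if $b_j$ is odd. Put $\widetilde X=X\oplus\bigoplus_{\nu,j}X_{\nu j}$. The part of $\cR(\widetilde X)$ that has degree one in $X_{\nu j}$, and degree zero in the other new summands, is a copy of $\Omega$ up to parity. Let $m^\nu_{ji}$ and $\tau^\nu_j$ be the elements of this copy that correspond to $db_i$ and $dT$. By (\ref{eq chain}),
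\begin{equation}\label{eq matrix}
\tau^\nu_j=\sum_i m^\nu_{ji}\,T_i.
\end{equation}
The $b_i$ and the $m^\nu_{ji}$ are linearly independent modulo $\cR(\widetilde X)_+^2$. So, by Corollary \ref{cor big}, they are part of a free generating set of $\cR(\widetilde X)$.

The entry $m^\nu_{ji}$ is even precisely when $b_i$ and $b_j$ have the same parity. Thus, modulo its odd entries, the matrix $m^\nu$ has two diagonal blocks. Let $\Delta_\nu$ be the product of their determinants. The odd entries generate a nilpotent ideal, so $m^\nu$ is invertible once $\Delta_\nu$ is inverted. By (\ref{eq matrix}), there is therefore a positive power $D_\nu$ of $\Delta_\nu$ such that
\begin{equation}\label{eq Cramer}
D_\nu T_i\in(\tau^\nu_1,\dots,\tau^\nu_s)\subset\cR(\widetilde X)\qquad\text{for all }i.
\end{equation}
The elements $D_0,\dots,D_s$ are nonconstant polynomials in disjoint sets of even free generators. Hence they form a regular sequence in $\cR(\widetilde X)$.

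\medskip
\emph{Step 2: two copies of $R$.}
Let $\cM=\Gamma(\Sym\widetilde X\otimes R\otimes R)$. The two copies of $R$ give two homomorphisms $\cR(\widetilde X)\to\cM$, written $x\mapsto x'$ and $x\mapsto x''$. By Corollary \ref{cor big}, each of them makes $\cM$ a free module. In particular, $D_0',\dots,D_s'$ is a regular sequence in $\cM$, and $\cM$ is free over $B=K[b_1'',\dots,b_s'']$.

Since $T$ lies in $A$, the elements $\tau^\nu_j$ do not involve $R$. So $(\tau^\nu_j)'=(\tau^\nu_j)''$. By (\ref{eq matrix}), these elements lie in the ideal $(T_1'',\dots,T_s'')$ of $\cM$. By (\ref{eq Cramer}), the class of $T_i'$ in
\[ \cM/(T_1'',\dots,T_s'')=\cM\otimes_B B/(T_1'',\dots,T_s'') \]
is killed by every $D_\nu'$. Lemma \ref{lem depth} shows that this class is zero. Taking the part of degree zero in all the $X_{\nu j}$ gives
\begin{equation}\label{eq descent}
T_i'\in(T_1'',\dots,T_s'')\subset\Gamma(S\otimes R\otimes R).
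\end{equation}

\medskip
\emph{Step 3: the generators are finite.}
Let $N=(S\otimes R)/I$, and let $\zz\subset S_+$ be the kernel of $S\to N$. So $\zz\otimes R\subset I$. Statement (\ref{eq descent}) says that $T_i\in\Gamma(S\otimes R)$ maps to zero in $\Gamma(N\otimes R)$. By exactness, $T_i\in\Gamma(\zz\otimes R)$. Hence
\[ \zz\otimes R=I. \]

It follows that the $R$-module $(\zz/S_+\zz)\otimes R$ is generated by the homogeneous elements $T_1,\dots,T_s$. So it is a quotient of $U\otimes R$ for some $U\in\sVec$. A Schur functor that kills $U$ therefore kills $\zz/S_+\zz$. Since $\CC$ is purely infinite, $\zz/S_+\zz$ is a sum of copies of $\one$ and $\Pi\one$. By semisimplicity, $\zz$ is generated by homogeneous elements $z_1,\dots,z_l$ of $A_+$.

Finally, (\ref{eq chain}) shows that $T\in\Gamma(S_+\zz\otimes R)$. So the image of $T$ in $\Gamma(S/S_+\zz)$ vanishes after tensoring with $R$, and is therefore zero. By exactness of $\Gamma$,
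\[ T\in\Gamma(S_+\zz)=\sum_jA_+z_j\subset A_+^2. \qedhere\]
\end{proof}

\subsection{Free circuit algebras}

Let $\CC$ be an arbitrary tensor category over $\Bbbk$ again.

\begin{thm}\label{thm free}
Let $X$ be an object of $\CC$, and put $F=(\Sym X)_\f$. If $W\subset F_+$ is a graded complement to $F_+^2$, then $\Sym W\to F$ is an isomorphism.
\end{thm}

\begin{proof}
It suffices to check this after applying $\omega$. By Proposition \ref{prop reduce}, we may therefore assume that $\CC$ is purely infinite, and we must show that $\Gamma(\Sym X)$ is freely generated by any homogeneous lift of a basis of its indecomposables. This may be checked after extending scalars to $K$. By Proposition \ref{prop descent}, such a lift remains linearly independent in $\cR_+/\cR_+^2$. So it is algebraically independent, by Corollary \ref{cor big}.
\end{proof}

The multilinear form of the theorem is the one needed for circuit algebras. Given objects $Y_1,\dots,Y_n$ and a nonempty subset $J\subset\{1,\dots,n\}$, put $Y_J=\bigotimes_{j\in J}Y_j$. Define
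\[ Q(Y_J)=(Y_J)_\f\Big/\sum_{J=J'\amalg J''}(Y_{J'})_\f\otimes(Y_{J''})_\f, \]
where $J'$ and $J''$ are nonempty. This depends on the list $(Y_j)_{j\in J}$, and it is additive in each entry. For the full list it is also written $Q(Y_1,\dots,Y_n)$. By Proposition \ref{prop reduce},
\begin{equation}\label{eq Q}
\omega\,Q(Y_1,\dots,Y_n)\cong Q(\overline Y_1,\dots,\overline Y_n).
\end{equation}

\begin{cor}\label{cor multilinear}
For each $J$, choose a subobject $W_J\subset(Y_J)_\f$ that maps isomorphically to $Q(Y_J)$. Then the tensor product induces an isomorphism
\begin{equation}\label{eq partitions}
\bigoplus_\rho\ \bigotimes_{J\in\rho}W_J\xrightarrow{\ \cong\ }(Y_1\otimes\dots\otimes Y_n)_\f,
\end{equation}
where $\rho$ runs over the partitions of $\{1,\dots,n\}$. Moreover,
\begin{equation}\label{eq dual}
Q(Y_1^*,\dots,Y_n^*)\cong Q(Y_1,\dots,Y_n)^*.
\end{equation}
\end{cor}

\begin{proof}
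Apply Theorem \ref{thm free} to $X=\bigoplus_jY_j$, with a multigraded complement $W$ that extends the $W_J$. The part of multidegree $(1,\dots,1)$ is (\ref{eq partitions}). Now compare the dual of (\ref{eq partitions}) with the same decomposition for $Y_1^*,\dots,Y_n^*$. By induction on $n$, the summands with at least two blocks are isomorphic. Cancelling them gives (\ref{eq dual}).
\end{proof}

\section{Grafting indecomposable tensors}\label{sec graft}

Corollary \ref{cor multilinear} describes the external product of a circuit algebra. This section brings in the contractions.

Let $\CC$ be purely infinite. A homogeneous element of $\Gamma(Y_1\otimes\dots\otimes Y_n)$ is \emph{indecomposable} if its image in $Q(Y_1,\dots,Y_n)$ is nonzero. The objects $Y_i$ are its \emph{legs}. One might expect that joining two indecomposable tensors along a leg always gives an indecomposable tensor. This is false.

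\begin{ex}
In $\Rep(GL_t)$, write $V\otimes V^*=\one\oplus Y$. The canonical tensor with legs $V,V^*,Y$ is indecomposable. Joining two copies along $Y$ gives the projection of $V\otimes V^*$ onto $Y$. This is a combination of two Brauer diagrams, so it is decomposable.
\end{ex}

The next lemma shows that there is always some leg at which grafting succeeds.

\begin{lem}\label{lem graft}
Let $T$ be indecomposable with simple legs $Y_1,\dots,Y_m$, where $m\ge2$. For each $i$, let $u_i$ be indecomposable with legs $Y_i^*$ and $(Z_j)_{j\in I_i}$, where the sets $I_i$ are nonempty and disjoint. Then, for some $i$, the tensor $T_i$ obtained by contracting $T$ with $u_i$ along $Y_i$ is indecomposable.
\end{lem}

\begin{proof}
View $u_i$ as a homogeneous morphism $Y_i\to Z_{I_i}$. Since it is indecomposable, it does not factor through the subobject
\[ P_i=\sum_{\varnothing\ne J\subset I_i}(Z_J)_\f\otimes Z_{I_i\setminus J}\ \subset\ Z_{I_i}. \]
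As $Y_i$ is simple, there is a homogeneous morphism $\pi_i\colon Z_{I_i}\to Y_i$ with $\pi_iu_i=\mathrm{id}$ and $\pi_i(P_i)=0$.

Put $I=\coprod_iI_i$ and $\pi=\bigotimes_i\pi_i$, and let $F=(\bigotimes_iu_i)(T)\in\Gamma(Z_I)$. Then $\pi F=\pm T$. Use (\ref{eq partitions}) to write $F=\sum_\rho F_\rho$, where $\rho$ runs over the partitions of $I$. Since $T$ is indecomposable, there is a $\rho$ for which $\pi F_\rho$ is indecomposable. Fix this $\rho$.

No block of $\rho$ is contained in a single $I_i$, because $\pi_i(P_i)=0$. Let $\mathcal G$ be the graph on $\{1,\dots,m\}$ in which $i$ and $j$ are adjacent when some block of $\rho$ meets both $I_i$ and $I_j$. Then $\mathcal G$ is connected, since otherwise $\pi F_\rho$ would be decomposable. Choose a leaf $i$ of a spanning tree, so that $\mathcal G$ remains connected when $i$ is deleted.

Suppose that $T_i$ is decomposable. Applying the $u_j$ with $j\ne i$ then expresses $F$ as a sum of products. Each product is taken along a splitting $I=J'\amalg J''$ into nonempty subsets, in which every $I_j$ with $j\ne i$ lies entirely on one side. Expand the two factors of each product by (\ref{eq partitions}). Since that decomposition is direct and $F_\rho\ne0$, the partition $\rho$ refines one of these splittings. As $\mathcal G$ is connected without $i$, all the $I_j$ with $j\ne i$ lie on the same side, say in $J'$. Then $J''\subset I_i$, so $I_i$ contains a block of $\rho$. This is a contradiction.
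\end{proof}

For an object $X$ of an arbitrary tensor category, write
\[ Q_k=Q(\underbrace{X,\dots,X}_{k},\underbrace{X^*,\dots,X^*}_{k}). \]

\begin{prop}\label{prop progression}
Suppose that $Q(X^{c_1},\dots,X^{c_m})\ne0$ for some $m\ge3$ and some signs $c_i$. Then $Q_k\ne0$ whenever $k=1+j(m-2)$ with $j\ge1$.
\end{prop}

\begin{proof}
By (\ref{eq Q}), we may assume that the category is purely infinite. By additivity, there is an indecomposable tensor whose $m$ legs are simple summands of $X$ or $X^*$. Let $\mathcal Y$ consist of these legs and their duals. By (\ref{eq dual}), for every $Y\in\mathcal Y$ there is an indecomposable tensor with $m$ legs in $\mathcal Y$, one of which is $Y^*$.

Grafting these tensors by Lemma \ref{lem graft} raises the number of legs by $m-2$. So, for every $j\ge1$, there is an indecomposable tensor $T$ with legs $Y_1,\dots,Y_{k+1}$ in $\mathcal Y$, where $k=1+j(m-2)$.

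By (\ref{eq dual}), there is also an indecomposable tensor with legs $Y_1^*,\dots,Y_{k+1}^*$. Apply Lemma \ref{lem graft} once more, with a copy of this tensor as each $u_i$. For some $i$, the result is an indecomposable tensor with legs $Y_l$ and $Y_l^*$ for all $l\ne i$. In each such pair, one leg is a summand of $X$ and the other is a summand of $X^*$. Hence $Q_k\neq0$.
\end{proof}

\section{The growth theorem}\label{sec growth}

Let $X$ be an object of a tensor category, and put $\CC=\langle X\rangle$.

\begin{defn}
The object $X$ is \emph{classical} if $Q(X^{c_1},\dots,X^{c_m})=0$ for all $m\ge3$ and all signs $c_i$.
\end{defn}

We treat the nonclassical and classical cases in turn.

\subsection{The Bell bound}

Recall the estimate \cite{dB58}
\begin{equation}\label{eq Bell}
\log\Bell(N)=N(\log N-\log\log N-1)+o(N).
\end{equation}

\begin{prop}\label{prop Bell}
If $X$ is not classical, then $d_n\ge\Bell(2n)\,e^{-o(n)}$.
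\end{prop}

\begin{proof}
By Proposition \ref{prop progression}, for large $n$ we may choose $k=\frac12\log n+O(1)$ with $Q_k\ne0$. Let $j$ be the largest even integer with $kj\le n$. By (\ref{eq dual}), $Q_k$ is self-dual. So $Q_k^{\otimes j}$ contains $\one$.

Apply (\ref{eq partitions}) to $X^{\otimes kj}\otimes(X^*)^{\otimes kj}$. Consider the partitions into $j$ blocks, each with $k$ legs $X$ and $k$ legs $X^*$. Each of them contributes a summand $Q_k^{\otimes j}$, and hence a copy of $\one$. Therefore
\[ d_n\ge d_{kj}\ge\frac{((kj)!)^2}{(k!)^{2j}\,j!}. \]
Since $n-kj=O(\log n)$, Stirling's formula gives
\begin{gather*}
2\log (kj)!=2n(\log n-1)+o(n),\qquad 2j\log k!=2n(\log k-1)+o(n),\\
\log j!=2n+o(n).
\end{gather*}
Thus $\log d_n\ge2n(\log n-1-\log k)+o(n)$. As $\log k=\log\log n-\log2+o(1)$, the right side is $\log\Bell(2n)+o(n)$ by (\ref{eq Bell}).
\end{proof}

\subsection{Classical objects}

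\begin{prop}\label{prop classical}
If $X$ is classical, then $\CCb$ is equivalent to a category $\DD$ as in Section \ref{ssec Brauer}, with all $t_i\notin\mathbb Z$, and $\overline X$ corresponds to a linear object.
\end{prop}

\begin{proof}
Consider the simple summands of $\overline X$ other than $\one$ and $\Pi\one$. Choose representatives $V_1,\dots,V_r$ for them, up to duality and parity shift. Simple objects have nonzero dimension, and $\Pi$ changes the sign of the dimension. So $V_i$ is isomorphic to neither $\Pi V_i$ nor $\Pi V_i^*$.

If $V_i$ is self-dual, then it carries a symmetric or skew-symmetric form. Replacing $V_i$ by $\Pi V_i$ if necessary, assume that the form is symmetric, and put $G_i=O_{t_i}$. Otherwise put $G_i=GL_{t_i}$. In both cases $t_i=\dim V_i$. The universal properties give a symmetric monoidal functor $\DD\to\CCb$.

Apply (\ref{eq partitions}) in $\CCb$ to a list of objects $V_i$ and $V_i^*$. Blocks with one leg contribute zero. So do blocks with three or more legs, by (\ref{eq Q}) and the hypothesis. A block with two legs contributes an even line if the legs are dual, and zero otherwise. Hence the coloured Brauer diagrams form a basis of the invariants, and $\DD\to\CCb$ is fully faithful.

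By Proposition \ref{prop reduce}, $\CCb$ is generated by $\overline X$ and $\Pi\one$. So the functor is an equivalence. In particular $\DD$ is semisimple, and so no $t_i$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm classification}]
By Proposition \ref{prop Bell}, the hypothesis implies that $X$ is classical. The required functor is $\CC\to\CCb\simeq\DD$. For every tensor product $Y$ of copies of $X$ and $X^*$, we have
\[ \Hom(\one,Y)=\omega(Y_\f)^H=\Gamma(\overline Y)^H, \]
compatibly with products and contractions. So the circuit algebra of $X$ consists of the $H$-invariants in the Brauer circuit algebra of $\overline X$. The converse follows from (\ref{eq Brauer bound}), since tensor functors are faithful.
\end{proof}

It remains to compute the growth rate. In the situation of Proposition \ref{prop classical}, count the summands of $\overline X$ up to parity shift. Let $a_0$ be the multiplicity of $\one$. For factors $GL_{t_i}$, let $a_i$ and $a_i'$ be the multiplicities of $V_i$ and $V_i^*$. For factors $O_{t_j}$, let $c_j$ be the multiplicity of $V_j$.

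\begin{prop}\label{prop rate}
If $X$ is classical and $r\ge1$, then
\[ \lim_n\,(d_n/n!)^{1/n}=\sum_i(a_i+a_i')^2+2\sum_jc_j^2. \]
\end{prop}

\begin{proof}
Put $Z=X^{\otimes n}\otimes(X^*)^{\otimes n}$. For $U\in\CC_\f$, let $|U|$ be the dimension of the vector space underlying $\omega(U)$. Let $\bar d_n=|Z_\f|$. We first show that $d_n$ and $\bar d_n$ differ by at most a polynomial factor. Clearly $d_n\le\bar d_n$.

Let $\mu$ be the maximum of $[Z:U]/|U|$ over the simple finite objects $U$, where $[Z:U]$ denotes the multiplicity. Then $[Z:U]=\dim\Hom(X^{\otimes n}\otimes U,X^{\otimes n})$. By the Cauchy--Schwarz inequality,
\[ [Z:U]^2\le d_n\dim\End(X^{\otimes n}\otimes U)=d_n\dim\Hom(U\otimes U^*,Z)\le d_n\,\mu\,|U|^2. \]
Hence $\mu\le d_n$. So $\bar d_n\le d_n\sum_U|U|^2$, where $U$ runs over the distinct simple summands of $Z_\f$.

The last sum is the dimension of the space of matrix coefficients of $H$ on $\omega(Z_\f)$. Since $X$ is classical, (\ref{eq partitions}) writes $Z_\f$ as a sum of tensor products of at most $2n$ objects from a fixed finite list. So these matrix coefficients are polynomials of degree at most $2n$ in a fixed finite set of functions on $H$. The sum is therefore bounded by a polynomial in $n$.

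Now $\bar d_n$ counts coloured Brauer diagrams. Let $z_i$ be standard complex Gaussian variables and $x_j$ standard real Gaussian variables, all independent. By Wick's formula, $\bar d_n=\mathbb E\,|a_0+g|^{2n}$, where
\[ g=\sum_i(a_iz_i+a_i'\bar z_i)+\sum_jc_jx_j. \]
The real and imaginary parts of $g$ are independent centred Gaussians. The real part has variance $\sigma^2=\frac12\sum_i(a_i+a_i')^2+\sum_jc_j^2$, and the imaginary part has variance at most $\sigma^2$. Hence
\[ \sigma^{2n}(2n-1)!!\le\mathbb E\,|g|^{2n}\le(2\sigma^2)^n\,n!. \]
By Minkowski's inequality, adding $a_0$ changes the $2n$th root of this moment by at most $a_0$. Since $(2n-1)!!=2^nn!\,e^{o(n)}$, the limit is $2\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm growth}]
If $X$ is not classical, then (3) holds by Proposition \ref{prop Bell}. If $X$ is classical and $r\ge1$, then (2) holds by Proposition \ref{prop rate}. If $X$ is classical and $r=0$, then $\overline X$ lies in $\sVec$, so (1) holds. The three cases exclude one another by (\ref{eq Bell}).
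\end{proof}

In particular, the three families of Brauer categories have an intrinsic characterisation. Write $\Rep(Sp_t)$ for the analogue of $\Rep(O_t)$ with a skew-symmetric form.

\begin{cor}
Let $X\not\cong\one$ be simple, and suppose that every finite object of $\langle X\rangle$ is a multiple of $\one$. If $\liminf_n(d_n/\Bell(2n))^{1/n}<1$, then $\langle X\rangle$ is equivalent to $\Rep(GL_t)$, $\Rep(O_t)$ or $\Rep(Sp_t)$, where $t=\dim X\notin\mathbb Z$.
\end{cor}

\begin{proof}
The supergroup $H$ is trivial. So $\langle X\rangle\to\DD$ is fully faithful, and $\overline X$ is simple. As $X$ is not finite, $\overline X$ is a standard object, its dual, or a parity shift of one of these. A parity shift changes the sign of the dimension and exchanges symmetric and skew-symmetric forms. So $\overline X$ generates one of the three categories listed.
\end{proof}

\begin{rmk}
Every positive integer $r$ occurs as the limit in case (2). Take the sum of the standard objects in a product of $r$ categories $\Rep(GL_{t_i})$.
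\end{rmk}

\begin{rmk}
Semisimplicity cannot simply be omitted. Consider oriented Brauer diagrams whose strands carry labels in $\Bbbk[\epsilon]/(\epsilon^2)$, and give the closed loop labelled by $\epsilon$ a nonzero value. This circuit algebra has $d_n=2^nn!$. It contains a nilpotent endomorphism with nonzero trace, so it does not embed in the Brauer circuit algebra of any linear object.

For an object of a non-semisimple abelian tensor category, the theorems apply to its image in the semisimplification \cite{AK02}. Whether such a category itself satisfies an analogue of Theorem \ref{thm classification} is not settled here. Neither is the case of positive characteristic.
\end{rmk}

\end{document}
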